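\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dis}{dis}
\def\RR{\mathcal R}\def\CC{\mathcal C}\def\NN{\mathcal N}\def\IR{\mathbb R}\def\dd{\mathfrak d}\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\title{On smooth soliton models of Ricci flow singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Every finite-time singularity of the Ricci flow is modelled on a noncollapsed $\mathbb F$-limit metric soliton, but this model may itself be singular. We show that a smooth soliton model always exists. In every dimension, and with no curvature assumption, some blow-up sequence converges smoothly to a complete nonflat manifold which is either a gradient shrinking soliton or Ricci-flat with Euclidean volume growth. The main step is a Liouville theorem for Ricci flows near Ricci-flat cones.
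\end{abstract}

\tableofcontents

\section{Introduction}

Hamilton \cite{Ham95} proposed to study a singularity of the Ricci flow through its \emph{singularity models}, the smooth complete limits of parabolic rescalings. The expectation that solitons are always found among them has guided the subject ever since; see \cite[Conjecture 1.1]{Bam20c}. We recall the main general results.
\begin{enumerate}
\item (\cite{Per02}) In dimension three, a shrinking soliton is always a singularity model.
\item (\cite{Nab10,EMT11}) The same holds in all dimensions for Type I singularities.
\item (\cite{Bam20a,Bam20b,Bam20c}) In general, blow-ups $\mathbb F$-converge to metric solitons, which may have a singular set of codimension at least four. In dimension four these are orbifolds.
\item (\cite{CMZ24}) Metric solitons share the potential, scalar curvature, Sobolev and volume estimates of smooth shrinkers.
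\end{enumerate}

A singular metric soliton is not a model in Hamilton's sense, and singular ones do occur \cite{App19,Sto19}. In those examples a smooth Ricci-flat manifold bubbles off at the singular set. In general, zooming in produces only an ancient flow, and there is a basic obstacle to saying more. A non-Ricci-flat bubble of size $s$ along a stratum of codimension $m$ contributes about $s^{m-4}$ to the space-time integral of $|\Ric|^2$. For $m>4$ this tends to zero, so entropy monotonicity does not prevent the bubbles from moving forever. The purpose of this article is to overcome this obstacle.

\subsection{Smooth singularity models}

\begin{Theorem}\label{main}
Let $(M^n,g_t)_{t\in[0,T)}$ be a Ricci flow on a closed manifold which becomes singular at $T<\infty$. Then there are $x_i\in M$, $t_i\to T$ and $\lambda_i\to\infty$ such that $(M,\lambda_ig_{t_i+t/\lambda_i},x_i)_{t\le0}$ converges in the smooth Cheeger--Gromov--Hamilton sense to a complete nonflat flow, which is either a gradient shrinking soliton or Ricci-flat with Euclidean volume growth.
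\end{Theorem}

The second alternative cannot be dropped, because there are singularities with bounded scalar curvature \cite{OAI26}. To our knowledge the theorem is new in every dimension $n\ge5$. It does not assert that every model is a soliton.

The \emph{entropy} of an ancient flow is the limit $\lim_{\tau\to\infty}\NN_x(\tau)$ of its pointed Nash entropy, which does not depend on $x$. For a shrinker it is the soliton entropy. For a Ricci-flat manifold it is the logarithm of the asymptotic volume ratio. We write \emph{smooth soliton} for a complete nonflat gradient shrinker or a complete nonflat Ricci-flat manifold.

\begin{Theorem}\label{ancient}
Every complete nonflat ancient Ricci flow with bounded curvature and entropy $W>-\infty$ has a sequence of pointed rescalings converging smoothly to a smooth soliton of entropy at least $W$.
\end{Theorem}

\subsection{The entropy gap}

The gap theorem \cite[Theorem 6.3]{CMZ24} and the $\eps$-regularity theorem \cite[Theorem 10.2]{Bam20a} involve unspecified constants. These are now controlled by smooth solutions of elliptic equations. Let $W_n$ be the supremum of the entropies of $n$-dimensional smooth solitons, and let $\varrho$ be the curvature radius.

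\begin{Corollary}\label{gap}
\begin{enumerate}
\item[(a)] If a sequence of Ricci flows has a non-Gaussian noncollapsed metric soliton of entropy $W$ as $\mathbb F$-limit, then suitable rescalings of the sequence converge to a smooth soliton of entropy at least $W$. In particular $W\le W_n$.
\item[(b)] On a complete Ricci flow with bounded curvature, $\NN_x(r^2)\ge W_n+\eps$ implies $\varrho(x)\ge c(n,\eps)r$.
\end{enumerate}
\end{Corollary}

\subsection{A Liouville theorem}

In Section 2 we pass to a model of maximal entropy. If it has no smooth soliton limit, we obtain an eternal flow with $R\not\equiv0$ which is close to a cone $\IR^k\times C(Y)$ wherever $R$ is small. Theorem \ref{liouville} says that no such flow exists.

The reason is a conservation law. Since $(\partial_t-\Delta)R=2|\Ric|^2$, moving bubbles emit a flux of scalar curvature, and this flux is the time derivative of a mass. Bubbles that stay small cannot store that much mass. To prove this we compare two time slices down to very small scales (Section 6). The comparison uses linear estimates on one fixed cone (Section 4), so we must also show that the cone does not drift from scale to scale (Section 5). Section 3 contains local estimates, and Section 7 concludes the proof.

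Several ideas come from elsewhere. The dichotomy is in the spirit of Lin--Wang's work on harmonic map flow \cite{LW99}. Section 4 follows the methods of Cheeger--Tian \cite{CT94} and Mazzeo \cite{Maz91}. Section 5 is modelled on Simon's use of the {\L}ojasiewicz inequality \cite{Sim83}, particularly for singular sets without gaps \cite{Sim95}; compare \cite{CM14}. The conservation law is a local relative of the invariance of ADM mass under Ricci flow \cite{DM07}. The scales in Lemma \ref{peak} are P\'olya peaks.

\section{Reduction to a Liouville theorem}

\subsection{Cones and charts}

On a Ricci flow space-time, let $\varrho(x)$ be the supremum of all $r\le\operatorname{inj}(x)$ such that $B(x,r)$ is relatively compact, survives backward for time $r^2$, and has $|\Rm|\le r^{-2}$ during that time. Put
\[u=\varrho^2R,\qquad \hat g=\varrho^{-2}g+\varrho^{-4}dt^2.\]
For noncollapsed complete flows with bounded curvature, $\varrho$ is comparable to the radius used in \cite{Bam20a}. By pseudolocality it varies by a bounded factor on $\hat g$-balls of a definite size, and the geometry at scale $\varrho$ is bounded. We write $\hat d$ and $\hat B$ for $\hat g$-distances and balls within a time slice. All $C^l$-norms are scale invariant. The \emph{distortion} of a map $F$ is the $C^{10}$-norm of $F^*g'-g$.

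A \emph{cone} is $X=\IR^k\times C(Y)$ with metric $dz^2+dr^2+r^2\gamma$. Here $m=n-k\ge4$, and $(Y^{m-1},\gamma)$ is closed and connected, satisfies $\Ric=(m-2)\gamma$, and is not the unit sphere. Its regular part is $X^\circ=\{r>0\}$. A \emph{piece} is a set $\{|z-z_0|<D\rho,\ \rho/D<r<D\rho\}$, and $\rho$ is its scale.

Let $\CC$ be a family of cones whose links form a $C^\infty$-compact set. Rescale so that $\varrho(x)=1$ and $t(x)=0$. An \emph{$\eta$-chart at $x$} is an embedding of $\{|z|<\eta^{-1},\eta<r<\eta^{-1}\}\times(-\eta^{-1},0]$, for some $X\in\CC$, with the following properties. It preserves $t$ and $\partial_t$. It pulls the metric back to one that is $\eta$-close in $C^{[1/\eta]}$ to that of $X$. It sends a point with $z=0$ and $C^{-1}\le r\le C$ to $x$, where $C=C(\CC)$. In a chart, $\varrho$ is comparable to $r$.

\begin{Theorem}\label{liouville}
Let $\RR$ be a connected Ricci flow space-time without boundary, complete for $\hat g$, with bounded geometry at scale $\varrho$ as above. Assume that $R\ge0$, that $\varrho$ is unbounded, and that:
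\begin{enumerate}
\item[(A)] for every $\eta>0$ there is $\eps>0$ such that each point with $u\le\eps$ has an $\eta$-chart;
\item[(B)] $u\to0$ uniformly as $\varrho\to\infty$.
\end{enumerate}
Then $R\equiv0$.
\end{Theorem}

\subsection{Flows of maximal entropy}

We use the following parts of Bamler's theory, which applies to complete flows with bounded curvature by \cite[Appendix]{Bam21}.
\begin{itemize}
\item $\NN_x(\tau)$ is nonincreasing in $\tau$. For $\tau\gg r^2$ it changes by $O(r/\sqrt\tau)$ when $x$ moves in a $P^*$-ball of radius $r$. A $\hat g$-ball of radius $A$ about $x$ lies in $P^*(x,C(A)\varrho(x))$. See \cite[Corollary 5.11 and \S9]{Bam20a}.
\item Noncollapsed sequences subconverge to $\mathbb F$-limits with singular set of codimension at least four. Time slices are completions of their connected regular parts. The convergence is smooth exactly where the curvature radii stay bounded below, and Nash entropies converge. See \cite[\S2]{Bam20c}.
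\item If $\iint|\Ric|^2d\nu\,dt\to0$, the limit is static and Ricci-flat. If the Nash entropy of the limit is constant, it is a metric soliton, and then either $R>0$ or it is a Ricci-flat metric cone with vertex at the base point. See \cite[Theorems 2.16 and 2.18]{Bam20c}.
\end{itemize}

We also use point picking in the following form.

\medskip\noindent\textbf{(P)} \emph{If $\liminf\NN_{x_i}(\tau_i)\ge W$ and $\tau_i/\varrho(x_i)^2\to\infty$, then rescalings of the flows subconverge to a complete nonflat ancient flow with bounded curvature and entropy at least $W$.}
\medskip

Indeed, let $A_i\to\infty$ slowly. Replace $x_i$, as long as possible, by a point in its backward $\hat g$-ball of radius $A_i$ with less than half the curvature radius. The final point lies in $P^*(x_i,C(A_i)\varrho(x_i))$, so the entropy bound persists.

Consider the flow in Theorem \ref{ancient}, together with all complete nonflat ancient flows of bounded curvature that are limits of its rescalings. Normalize them by $\inf\varrho\ge\frac12$, with $\varrho\le1$ at the base point. By compactness one of them, say $M$, has maximal entropy $W_*\in[W,0)$. It has $R\ge0$. By (P) and maximality,
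\begin{equation}\label{unif}
\NN_x\big(A^2\varrho(x)^2\big)\to W_*\quad\text{as }A\to\infty,\text{ uniformly in }x.
\end{equation}
Hence every singular point $p$ of an $\mathbb F$-limit of rescalings of $M$ has $\NN_p\equiv W_*$, and its past is a metric soliton. From now on \emph{assume that no limit of rescalings of $M$ is a smooth soliton}. Any such limit would have entropy at least $W_*$.

\begin{Lemma}\label{deep}
Suppose $w_i$ lies in the backward neighborhood $P^{*-}(y_i,A\varrho(w_i))$ with $A$ fixed, and $\varrho(y_i)/\varrho(w_i)\to0$. Then $u(w_i)\to0$.
\end{Lemma}
\begin{proof}
Rescale so that $\varrho(w_i)=1$. By \eqref{unif}, the limit based at $y_i$ is a non-Gaussian metric soliton. It is not smooth, so it has a singular point $p$ at time $-1$. The past of $p$ is also a metric soliton, so $\tau\int R\,d\nu_{p;-1-\tau}$ does not depend on $\tau$.

By \cite[Theorem 1.1]{CMZ24} and the soliton identities, $R$ grows at most quadratically in space, uniformly for $t\in[-2,-1]$. The measures $\nu_{p;-1-\tau}$ have bounded second moments. Letting $\tau\to0$ therefore gives $R\equiv0$. The backward worldlines of the $w_i$ converge into the regular part, and the claim follows.
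\end{proof}

\begin{Lemma}\label{charts}
$M$ satisfies (A) for a compact family $\CC$.
\end{Lemma}
\begin{proof}
Let $\varrho(x_i)=1$ and $R(x_i)\to0$. Since $2\iint|\Ric|^2d\nu_{x_i}dt\le R(x_i)$, the limit is a static Ricci-flat space $X$. By pseudolocality, the convergence on its regular part extends to the final time. Thus $X\ne\IR^n$, and by our assumption $X$ is singular.

It is a metric cone with respect to each of its singular points. A cone with two vertices splits off the line through them. Splitting off as many lines as possible, we get $X=\IR^k\times C(Y)$ with singular set $\IR^k\times\{o\}$. So $X$ is a cone in our sense.

Let $\CC$ be the set of all cones that are limits of rescalings of $M$. Their links are uniformly noncollapsed. If the curvatures of the links were unbounded, rescaling at points of maximal curvature would give a smooth nonflat Ricci-flat limit. Hence $\CC$ is compact.
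\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{ancient}, assuming Theorem \ref{liouville}]
By (A) there is $\eps_0$ such that each point with $u\le\eps_0$ has, in its time slice and at bounded $\hat d$-distance, a point of half its curvature radius. Call a point \emph{active} if $u>\eps_0$.

Fix $y\in M\times\{0\}$ and let $s\to\infty$. An $H_n$-center of $y$ at time $-s^2$ has $\varrho\le Cs$, because $W_*<0$. Starting there, halve the curvature radius until an active point is reached. This happens because $\inf\varrho>0$, and the point lies in $P^{*-}(y,Cs)$. By Lemma \ref{deep}, the active points in $P^{*-}(y,2Cs)$ have $\varrho=o(s)$.

Fix $A$. Move, as long as possible, to an active point within space-time $\hat g$-distance $A$ which has at least twice the curvature radius. The total displacement is $o(s)$, so the process stops. Letting $A\to\infty$, we obtain active points $x_i$, rescaled to $\varrho(x_i)=1$, with the following property: the \emph{two-sided} $\hat g$-balls of radius $A_i\to\infty$ about $x_i$ contain no active point with $\varrho>2$.

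These balls subconverge smoothly to a connected $\hat g$-complete space-time $\RR$, with $R>0$ at its base point. It satisfies (A). It contains the regular part of the $\mathbb F$-limit based at $x_i$. Any blow-down of that limit has regular points, so $\varrho$ is unbounded on $\RR$.

For (B), take $w$ with $\varrho(w)$ large. In the approximating flows we can halve the radius repeatedly, until we reach a point with $\varrho\le2$ at distance at most $C\varrho(w)$. Lemma \ref{deep} then shows that $u(w)$ is small. This contradicts Theorem \ref{liouville}.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{main} and Corollary \ref{gap}]
In each case (P) produces a flow to which Theorem \ref{ancient} applies, and we take a diagonal sequence. For Theorem \ref{main}, the entropy bound is Perelman's. For (a), use \cite[Theorem 3.1]{CMZ24}, which rescales the sequence so that $\NN_{x_i}(T_i)\to W$ with $T_i\to\infty$. The radii $\varrho(x_i)$ stay bounded because the limit is not Gaussian. For (b), argue by contradiction.
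\end{proof}

\section{Local estimates}

In the rest of the paper $\RR$ is as in Theorem \ref{liouville}, and we assume $R\not\equiv0$. Fix a metric on $\CC$. Overlapping $\eta$-charts differ on compact sets by almost isometries. So the cone $X(x)$ of a chart at $x$ is determined up to an error that tends to zero with $u(x)$. We make one choice for each $x$.

\subsection{Almost isometries}

\begin{Lemma}\label{rigid}
Let $\gamma,\gamma'$ be metrics near the link of $X\in\CC$. Let $F$ map a piece of $\IR^k\times C(Y,\gamma)$ to $\IR^k\times C(Y,\gamma')$ with small distortion $d$. Then $F$ is $Cd$-close to the product of a rigid motion of $\IR^k$, the identity in $r$, and a diffeomorphism of $Y$. If both cones are $X$, then $F$ is $Cd$-close to an isometry of $X$.
\end{Lemma}
\begin{proof}
By Obata's theorem, the only functions on the piece with zero Hessian are the affine functions of $z$. The Hessians of $z'\circ F$ and of $(r'^2+|z'|^2)\circ F-r^2-|z|^2$ are $O(d)$. Hence $z'$ is a rigid motion of $z$ up to $O(d)$, and $r'^2=r^2+\text{affine}+O(d)$. The equation $|\nabla r'|=1$ makes the affine term $O(d)$.

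The $Y$-component of $F$ is then independent of $(z,r)$ up to $O(d)$, and it has degree one by comparison of volumes. The last assertion is the corresponding standard fact on the closed manifold $Y$.
\end{proof}

In particular, the Killing fields of a piece are those of $\IR^k\times Y$.

We also use \emph{harmonic replacement}. Suppose $F^*g'-g$ is $O(d)$ in $C^2$ on a piece, and both Ricci tensors are $O(d)$ in $C^{10}$. Then the harmonic map with the boundary values of $F$ is $Cd$-close to $F$, and has distortion at most $Cd$ on a smaller piece. This is elliptic regularity for the Ricci equation in harmonic gauge.

\subsection{Scalar curvature}

Fix a large constant $K_0=K_0(\CC)$. Let $q(x)$ be the supremum of $u$ on the worldline of $x$ during $[t(x),t(x)+K_0\varrho(x)^2]$. If $q(x)$ is small, then by (A) the worldline survives this interval and the chart at $x$ extends to its end.

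\begin{Lemma}\label{harnack}
Let $\varrho(x)=1$ and $t(x)=0$, and let $q(x)$ be small depending on $D$ and $\Lambda$.
\begin{enumerate}
\item[(a)] On $\{|z|<D,\ D^{-1}<r<D,\ -D<t<K_0/2\}$ we have $R+|\nabla^l\Ric|^2\le C_{D,l}\,q(x)$.
\item[(b)] Let $y_1,\dots,y_N$ be $\hat g$-separated points of scale $\varrho\approx\Lambda^{-1}$ in $\{|z|<D,|t|<K_0/4\}$, with $\Lambda$ large. Then
\[N\le C\Lambda^{k+2},\qquad \sum_iq(y_i)\le C\Lambda^{k+2}\Lambda^{m-4}q(x),\]
with $C$ independent of $\Lambda$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We have $R\ge0$ and $(\partial_t-\Delta)R=2|\Ric|^2$. Comparison with a Dirichlet heat kernel shows that the value of $R$ at a later point bounds $\iint(R+|\Ric|^2)$ over the given region. Interior estimates for $\partial_t\Ric=\Delta_L\Ric$, and then for $R$, give (a).

The same argument bounds $q(y_i)$ by $C\Lambda^{-2}$ times the average of $R$ over a later piece of scale $\Lambda^{-1}$. So it suffices to show that the integral of $R$ over $\{r\approx\Lambda^{-1}\}$ is at most $C\Lambda^{-2}q(x)$.

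Let $q(x)\to0$ with $\Lambda$ fixed, and average the limit of $R/q(x)$ over $Y$. This gives a nonnegative supersolution of the heat equation on $\IR^n\setminus\IR^k$. It extends across the polar set $\IR^k$. By (a), it is locally a bounded function plus the heat potential of a measure of bounded mass. Since $m\ge3$, the space-time integral of the heat kernel over $\{r<\lambda\}$ is at most $C\lambda^2$.
\end{proof}

A \emph{chain} is a sequence $x_0,x_1,\dots$ in one time slice with $\varrho(x_{j+1})\le\varrho(x_j)/2$ and with $\hat d(x_j,x_{j+1})$ bounded in terms of $\CC$. By (a), $q(x_{j+1})\le Cq(x_j)$ whenever $q(x_j)$ is small. In a chart, each step down expands $z$-distances, measured at the current scale, by a definite factor. This has the following consequence.

\medskip\noindent\textbf{(G)} \emph{If $x$ is the end of a chain of length $Cd$ starting at $x'$, then every point of $\hat B(x,d)$ is the end of a chain of length at most $C'd$ starting at $x'$, provided $q$ stays small along these chains.}

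\subsection{Choice of scales}

Put $\theta=1/10$.

\begin{Lemma}\label{peak}
There are $\kappa\ge0$ and points $x_i$ with $\delta_i^2:=u(x_i)\to0$ such that, after rescaling to $\varrho(x_i)=1$,
\begin{equation}\label{pk}
u\le2\delta_i^2\,\varrho^{-2\kappa}\max(\varrho^\theta,\varrho^{-\theta})\quad\text{on }\RR.
\end{equation}
\end{Lemma}
\begin{proof}
Suppose $R$ vanished wherever $\varrho$ is large. Then (A) would embed some $X^\circ\times\IR$ in $\RR$. This set is open and $\hat g$-complete, so it would be all of $\RR$, contrary to $R\not\equiv0$.

Hence $R>0$ at points of arbitrarily large radius. By (B), all points of large radius have charts extending into the future. Apply the weak Harnack inequality repeatedly, moving forward in time and doubling the radius. This gives points with $\varrho\to\infty$ and $u\ge c\varrho^{-N}$. So $\kappa=\sup\{a\ge0:u\varrho^{2a}\text{ is bounded}\}$ is finite.

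The function $u\varrho^{2\kappa+\theta}\min(1,(S/\varrho)^{2\theta})$ is bounded, and its supremum tends to infinity with $S$. Choose $x_i$ where it exceeds half its supremum, for $S=S_i\to\infty$. Then \eqref{pk} holds and $\varrho(x_i)\to\infty$ before rescaling, so $\delta_i\to0$.
\end{proof}

\section{Linear analysis on a cone}

Fix a cone $X$, and put
\[\|h\|_b^2=\int|h|^2r^{2b-m},\qquad b_*=\max\big(\tfrac32,\tfrac{m-2}2\big).\]
For time-dependent tensors the integral includes time. In radially parallel frames, $\Delta_L=\Delta_z+\partial_r^2+\frac{m-1}r\partial_r-r^{-2}P$, with $P$ self-adjoint and elliptic on $Y$. The \emph{roots} are the numbers $\alpha$ for which $\alpha(\alpha+m-2)$ is an eigenvalue of $P$.

For each eigenvalue, one of the two radial solutions is at least as singular as $r^{-b_*}$. For $m\ge5$ this holds because the two roots sum to $2-m$. For $m=4$ it holds because $X$ is flat, so that $P\ge0$.

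\begin{Lemma}\label{interior}
Let $0<b<b_*$, with $-b$ not a root. Suppose $\partial_th=\Delta_Lh$ on $\{r,|z|,|t|<2\}$ and $\|h\|_b<\infty$. Then for all $l$ and $N$,
\[\sup_{|z|,|t|<1}\int_{r<1}|\partial^l_{z,t}h|^2r^{2b-m}\,dV_{C(Y)}\le C\|h\|_N^2.\]
\end{Lemma}
\begin{proof}
For compactly supported $h$ we claim that
\begin{equation}\label{carl}
\|h\|_b+\|r\nabla h\|_b\le C\|r^2(\partial_t-\Delta_L)h\|_b.
\end{equation}
Take the Fourier transform in $(z,t)$, with dual variables $(\xi,\omega)$, and expand in eigensections of $P$. For large eigenvalues the resulting ordinary differential operator is coercive.

For each of the finitely many other eigenvalues, scale so that $|\xi|^2+i\omega$ has modulus one. The operator is Fredholm because $-b$ is not a root. Its only solution decaying at infinity is a Bessel function of type $K$, which is too singular at $r=0$ to have finite norm. So the operator is injective. Compactness of the set of parameters gives \eqref{carl}.

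Apply \eqref{carl} to $\zeta^Nh$, where $\zeta$ is a cut-off function. This is allowed since $\|h\|_b<\infty$. The commutator terms carry a factor $r/\zeta$. They are absorbed where $r\le\eps\zeta$, and elsewhere they are bounded by $C\|h\|_{N}$. Repeat this for difference quotients in $(z,t)$, and use the Sobolev embedding in these variables.
\end{proof}

Let $\beta h=\dv h-\frac12d\tr h$, so that $\beta\mathcal L_Zg=\Delta Z$. We call the tensors $\mathcal L_Zg$ \emph{trivial}. On a piece, $[h]$ denotes the $C^3$-distance from $h$ to the closed subspace of trivial tensors. We need two facts about gauges.

\medskip\noindent\textbf{Bianchi gauge.} \emph{If $1<b<m/2$, one can solve $\Delta Z=\beta h$ locally with $\|Z/r\|_b+\|\nabla Z\|_b\le C(\|h\|_b+\|r\nabla h\|_b)$.} Indeed, solve Dirichlet problems on an exhaustion and test with $r^{2b-m}Z$. The weight is strictly superharmonic, so the resulting form is coercive.

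\medskip\noindent\textbf{Harmonic fields.} \emph{Suppose $\Delta Z=0$, and $\mathcal L_Zg$ and its first two scale-invariant derivatives have finite $\|\cdot\|_B$ for some $1<B<m-1$. Then $Z$ is locally bounded up to $r=0$, and $|\nabla Z|\le C/r$.} Indeed, $\Rm(\partial_r,\cdot)=0$, so $\nabla_{\partial_r}\nabla Z$ is a linear expression in $\nabla\mathcal L_Zg$. Two radial integrations and Hardy's inequality give $\|Z/r\|_B<\infty$. Thus the subharmonic function $|Z|$ is less singular than $r^{2-m}$, and hence bounded. Modulo Killing fields, these bounds are linear in the given norms.

\begin{Lemma}\label{decay}
\begin{enumerate}
\item[(a)] For $0<b<b_*$ there is $\sigma>0$ with the following property. If $D\Ric(h)=0$ on $\{r,|z|<2\}$ and $\|h\|_b+\|r\nabla h\|_b\le1$, then $[h]\le C_D\rho^{-b+\sigma}$ on pieces of small scale $\rho$ centered at $|z_0|<1/2$.
\item[(b)] There is $\theta_X\in(0,1)$ with the following property. Suppose $D\Ric(h)=0$ on $X^\circ$, and $[h]\le Ce^{2\theta_X d}$ on pieces at $\hat d$-distance $d$ from a fixed point. Then, modulo trivial tensors, $h=r^2\tau$, where $\tau$ is a transverse traceless infinitesimal Einstein deformation of $Y$.
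\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Take $b_1>\max(b,1)$ so close to $\max(b,1)$ that $b_1<1+b$ and there is no root in $[-b_1,-\max(b,1))$. In Bianchi gauge $h$ becomes $h_0$, with $\Delta_Lh_0=0$ and $\|h_0\|_{b_1}\le C$. By Lemma \ref{interior}, all $z$-derivatives of $h_0$ obey the same bound. Treat $\Delta_zh_0$ as an inhomogeneous term in the radial equations. We obtain, for some $\sigma>0$,
\begin{equation}\label{exp}
h_0=\sum_{-b_1<\alpha\le-b}r^\alpha\tau_\alpha(z)+O(r^{-b+\sigma}),
\end{equation}
where $\alpha$ runs over roots and the $\tau_\alpha$ are smooth in $z$. On a piece of scale $\rho$ about $z_0$, we may replace $\tau_\alpha(z)$ by $\tau_\alpha(z_0)$ at the cost $O(\rho^{1-b_1})$.

Every frozen term $r^\alpha\tau_\alpha(z_0)$ is trivial. Otherwise take the least $\alpha$ for which this fails at some $z_0$. Then $[h]\ge c\rho^\alpha$ for all small $\rho$ and all centers near $z_0$. Since $\alpha\le-b$, this contradicts $\|h\|_b<\infty$. This proves (a).

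(b) Rescale $\{r,|z|<2S\}$ to unit size, so that $[h]\le C(S/r)^{C\theta_X}$. Choose a gauge with this bound near $r=1$, and integrate inward to achieve $h(\partial_r,\cdot)=0$. The linearization of $\Rm(\partial_r,\cdot,\partial_r,\cdot)$ is gauge invariant, so it is bounded by $Cr^{-2}[h]$. In this gauge it acts on the components of $h$ by Euler operators with exponents $0$ and $\pm1$. Hence $|h|+r|\nabla h|\le CS^{C\theta_X}/r$.

We now argue as in (a), with $b_1$ close to $1$, and expand up to $\alpha=0$. If $\theta_X$ is small, all frozen terms with $\alpha<0$ are trivial.

The term with $\alpha=-1$ vanishes. It is the leading term, so it satisfies the Bianchi gauge and equals $\mathcal L_Zg$ with $Z$ harmonic, hence locally bounded. Since $\Delta|Z|^2=2|\nabla Z|^2$, we have $\int|\nabla Z|^2(r^2+|z|^2)^{1-n/2}<\infty$ near the vertex. This is impossible if $\mathcal L_Zg\ne0$ is homogeneous of degree $-1$.

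Freezing $z$ in the remaining terms costs a positive power of the scale. Return to the original scale and let $S\to\infty$. For small $\theta_X$ we find that, modulo trivial tensors, $h$ is a $z$-independent solution of degree zero in Bianchi gauge.

Its $zz$-components are harmonic functions of degree zero, hence constant and trivial. Its mixed components are harmonic one-forms of degree zero on $C(Y)$, hence parallel, hence zero. Write the rest as $f\,dr^2+2r\,dr\cdot w+r^2\gamma'$. Subtracting Lie derivatives along $\frac12rf\partial_r$ and $(\log r)w^\sharp$, with $w$ suitably modified, reduces it to $r^2(\gamma''-\log r\,\mathcal L_w\gamma)$. The $rr$ and $rY$ components of the linearized Ricci equation say that $\mathcal L_w\gamma$ is trace-free and divergence-free. So it vanishes, and $\gamma''$ is an infinitesimal Einstein deformation. By Obata's theorem, $\gamma''$ is transverse traceless modulo Lie derivatives.
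\end{proof}

\section{Constancy of the cone}

\begin{Proposition}\label{drift}
There is $C_*=C_*(\CC)$ such that for all $\eta,c>0$ the following holds when $\eps$ is small enough.
\begin{enumerate}
\item[(a)] If $q\le\eps$ on $\hat B(x,C_*d)$, where $d\le|\log\eps|$, then $X(y)$ is within $\eta$ of $X(x)$ for all $y\in\hat B(x,d)$.
\item[(b)] If $x_0,\dots,x_\ell$ is a chain with $q(x_j)\le\eps e^{-c(\ell-j)}$, then $X(x_\ell)$ is within $\eta$ of $X(x_0)$.
\end{enumerate}
\end{Proposition}

We use the {\L}ojasiewicz--Simon inequality for Perelman's $\nu$-functional \cite[\S4]{Kro15}. Near a positive Einstein metric $\gamma_X$, the functional $\nu$ is analytic and its gradient is $O(\Ric_\gamma-(m-2)\gamma)$. For some $\alpha\in(0,1]$,
\begin{equation}\label{loj}
|\nu(\gamma)-\nu(\gamma_X)|\le C\|\Ric_\gamma-(m-2)\gamma\|_{C^1}^{1+\alpha}.
\end{equation}

\begin{Lemma}\label{path}
For each $X\in\CC$ there is $\eps_X>0$ with the following property. Let $x_0,\dots,x_\ell$ be a chain, let $c>0$, and put $L_j=c\min(j,\ell-j)$. Suppose that on each $\hat B(x_j,L_j)$ we have $q\le\eps e^{-2L_j}$, and $X(\cdot)$ is within $\eps_X$ of $X$. Then the distance from $X(x_0)$ to $X(x_\ell)$ tends to zero with $\eps$, uniformly in $\ell$.
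\end{Lemma}
\begin{proof}
Let $\dd(y)$ be the infimum of
\[(\text{distortion of }F)+\|\Ric_\gamma-(m-2)\gamma\|_{C^{8}}.\]
Here $\gamma$ runs over the metrics near $\gamma_X$, and $F$ over the embeddings of a fixed piece of $\IR^k\times C(Y,\gamma)$ centered at $y$. Let $\gamma_y$ be a near minimizer. Up to errors of the size of $\Ric$, the number of derivatives is immaterial: one can smooth $\gamma$ by normalized Ricci flow and $F$ by harmonic replacement.

By Lemma \ref{rigid}, the links at nearby points agree modulo diffeomorphisms up to $O(\dd)$, and the embeddings can be glued with errors of that order.

Let $\eta$ be the maximum of $\sqrt\eps$ and of $\dd$ on the balls. By (A), $\eta\to0$ with $\eps$. Put
\[\eta_j=\eta e^{-\theta_XL_j},\qquad D_j=\eta_j+\sup_{y\in\hat B(x_j,L_j)}e^{-\theta_X\hat d(x_j,y)}\dd(y),\qquad \nu_j=\nu(\gamma_{x_j})-\nu(\gamma_X).\]
Consecutive $D_j$ are comparable. Consecutive links differ by $O(D_j)$, so $|\nu_{j+1}-\nu_j|\le CD_j^2$. By \eqref{loj}, $|\nu_j|\le CD_j^{1+\alpha}$.

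\medskip\noindent\textbf{Claim.} \emph{There is $p$ such that $\nu_{j+p}-\nu_j\ge c_XD_j^2$ whenever $\eps_X$, $\eps$ and $\eta_j/D_j$ are small enough.}
\medskip

Consider a sequence along which these three numbers tend to zero. Let $y$ nearly attain the supremum, and put $\delta=\dd(y)$. Since $\dd\le\eta$, the distance from $y$ to the boundary of the ball tends to infinity. Near $y$ we have $\dd\le2e^{\theta_X\hat d(y,\cdot)}\delta$, and $\Ric=o(\delta)$ by Lemma \ref{harnack}(a). Gluing embeddings, we write the metric on larger and larger pieces as $dz^2+dr^2+r^2\gamma_y+\delta h$. In the limit,
\[D\Ric(h)=-E,\qquad E=\lim\delta^{-1}\big(\Ric_{\gamma_y}-(m-2)\gamma_y\big),\qquad [h]\le Ce^{2\theta_X\hat d}.\]

Let $\mathsf L$ be the linearization of $\Ric-(m-2)\gamma$ at $\gamma_X$. By Obata's theorem, the trace of $E$ can be removed by $\mathsf L$ of a conformal variation. By the Bianchi identity, what remains is transverse traceless. Thus $E=\tau+\mathsf L\gamma_1$, with $\tau$ in the transverse traceless kernel of $\mathsf L$. We have
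\[D\Ric(r^2\gamma_1)=\mathsf L\gamma_1,\qquad D\Ric(r^2\log r\,\tau)=-\tfrac{m-2}2\tau.\]
Lemma \ref{decay}(b) therefore gives, modulo trivial tensors,
\[h=r^2\big(\tfrac2{m-2}\log r\;\tau+\gamma_2\big),\qquad\mathsf L\gamma_2=\tau-E,\qquad\|\gamma_2\|\le C.\]
If $\tau$ vanished, the link $\gamma_y+\delta\gamma_2$ would show that $\dd(y)=o(\delta)$. By a diagonal argument, $c\le\|\tau\|\le C$ for all such limits.

For every link within $O(\delta)$ of $\gamma_y$, the tensor $\Ric-(m-2)\gamma$ has kernel component $\delta\tau+o(\delta)$. Hence $c\delta\le\dd\le C\delta$ on any fixed ball about $y$, eventually, with constants independent of the ball. So $y$ is at bounded distance from $x_j$; otherwise moving toward $x_j$ would increase the weighted value. In particular $D_j$ is comparable to $\delta$.

From $x_j$ to $x_{j+p}$ the link changes by $\delta(-s\tau+O(1))$, where $s$ is comparable to $p$. The Hessian of $\nu$ at $\gamma_X$ annihilates $\tau$. The derivative of $\nu$ at $\gamma_{x_j}$ in the direction $-\tau$ is a positive multiple of $\delta\|\tau\|^2$, up to $o(\delta)$. Therefore $\nu_{j+p}-\nu_j\ge(cp-C)\delta^2+o(\delta^2)$, and the claim follows for large $p$.

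\medskip
Keep every $p$-th point of the chain. Then $\nu_{j+1}-\nu_j\ge cD_j^2-C\eta_j^2$ for all $j$. Let $H_j$ have increments $C\eta_j^2$ and vanish at the middle of the chain, so that $|H_j|\le C'\eta_j^2$. The numbers $\tilde\nu_j=\nu_j+H_j$ satisfy
\[\tilde\nu_{j+1}-\tilde\nu_j\ge cD_j^2,\qquad|\tilde\nu_j|\le CD_j^{1+\alpha}.\]
So the increments of $\operatorname{sign}(\tilde\nu_j)|\tilde\nu_j|^{\alpha/(1+\alpha)}$ are at least $cD_j$. This gives $\sum D_j\le C\eta^\alpha$, and that sum bounds the total change of the link.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
By compactness of $\CC$, we may assume that $\eta$ is much smaller than a Lebesgue number of the cover by $\eps_X$-balls.

(a) Let $d(y)$ be the distance from $y$ to the nearest point whose cone is not $\eta$-close to $X(y)$. If $d(x)<d$, point picking gives $y\in\hat B(x,2C_1d)$ with $d(y)\le d$ and with $d(\cdot)\ge d(y)/2$ on $\hat B(y,C_1d(y))$. On this ball all cones lie within $C\eta$ of $X(y)$.

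By (G), for large $C_1$, any two points of $\hat B(y,2d(y))$ are joined to a common point by chains of length at most $Cd(y)$, lying well inside that ball. Lemma \ref{path} applies to these chains with small $c$ and with $\sqrt\eps$ in place of $\eps$. For small $\eps$ this contradicts the definition of $d(y)$.

(b) Put $L_j=c'\min(j,\ell-j)$, with $c'$ small compared to $c$. By (G) and Lemma \ref{harnack}(a), we have $q\le C\eps e^{-2L_j}$ on $\hat B(x_j,C_*L_j)$. By (a), the cones on $\hat B(x_j,L_j)$ are close to $X(x_j)$. Now apply Lemma \ref{path} up to the first index at which $X(x_j)$ is at distance more than $\eta$ from $X(x_0)$. It shows that there is no such index.
\end{proof}

\section{Comparison of time slices}

Take the sequence from Lemma \ref{peak}, with $t(x_i)=0$, and drop the index $i$. After passing to a subsequence, the flows converge to $X^\circ\times\IR$ for some $X\in\CC$. By Lemma \ref{harnack}(a), $\Ric/\delta\to K$ and $R/\delta^2\to S$ smoothly on compact subsets. Here $S\ge0$ and $S\not\equiv0$, and
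\begin{equation}\label{K}
\begin{gathered}
\partial_tK=\Delta_LK,\qquad\beta K=0,\\
|K|\le Cr^{-2-\kappa}\max(r^\theta,r^{-\theta}),\qquad S\le Cr^{-2+\theta}\ \text{ for }r\ge1.
\end{gathered}
\end{equation}
Put $\kappa'=\min(\kappa,\frac{m-4}2)$. Fix $b'\in(\kappa'+\frac14,\kappa'+\frac13)$, and let $\sigma$ be given by Lemma \ref{decay}(a) for $b'$. Then fix $b$ with $\max(\kappa'+\frac14,b'-\sigma)<b<b'$.

Further parameters are chosen in this order: an integer $\Lambda$ large, $\eps$ small, $p$ large, $L$ large, and then arbitrary integers $J\ge p$ and $T\ge2$. Finally $i\to\infty$. In this section $C$ does not depend on these parameters unless a subscript says so. Put $r_j=\Lambda^{-j}$. For large $\Lambda$ we have $C^j\le r_j^{-\theta}$.

\subsection{Construction of the comparison map}

Let $(N,g_0)$ be the time slice at a time $t_1\in[0,1]$, to be chosen below. Let $o\in N$ lie on the worldline of $x_i$. For each $j\ge0$ fix a maximal $\hat g$-separated net in $\{r_j\le\varrho\le2r_j\}\subset N$, and divide $[-T,T]$ into intervals of length $r_j^2$.

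A \emph{node} of generation $j$ is a pair $P=(Q,I)$ of a net point and an interval. In the chart at $Q$, its \emph{box} is
\[\{|z|<Dr_j,\ r_j/(D\Lambda)<r<Dr_j\}\times\{t\in[-T,T]:\operatorname{dist}(t,I)<Dr_j^2\},\]
and the \emph{top} of the box is the part where $r>r_j/D$. The constant $D=D(\CC)\ll K_0$ is so large that the boxes still cover when their $z$- and $t$-sides are shrunk by a factor of $10$. Nodes of the same generation are \emph{neighbors} if their boxes meet.

Each node that we use gets a size $U(P)\in(0,\eps]$. It is \emph{dead} if $U(P)=\eps$ and \emph{alive} otherwise. The nodes used in generation $0$ are those with $\hat d(o,Q)\le c_1|\log\delta|$, and the outermost layer of them is declared dead. For small $c_1$, Proposition \ref{drift}(a) and \eqref{pk} show that their cones converge uniformly to $X$.

The nodes used in generation $j$ are those centered in the shrunken box of an alive node of generation $j-1$. One such node is chosen as the \emph{principal parent}. It and its neighbors are the \emph{parents}, and $U^-(P)$ is the sum of their sizes. A node with a dead parent is dead.

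Following principal parents up to generation $0$, with net point $Q_0$, define $\omega(P)=e^{-N_0\hat d(o,Q_0)}$. Choose $N_0$ so large that, in generation $0$, the sum of $\omega$ over the net points is bounded and its sum over the dead nodes is $o(\delta^2)$. The weights of neighbors and parents are comparable.

We now define time-preserving maps $\Psi_j$ into $\RR$, on the shrunken boxes of the alive nodes of generation $j$.

\medskip\noindent\emph{Generations $j\le J$.} Let $\Psi_j$ follow the worldlines from $N$. For nodes not already dead, put
\[U(P)=\delta^2+C_TL\,\sup\sum_{l\le10}r_j^l|\nabla^l\Ric|,\]
where the supremum is over the worldlines through the box, for $|t|\le T$. This dominates the distortion of $\Psi_j$.

\medskip\noindent\emph{Generations $j>J$.} Suppose the parents of $P$ are alive. Consider maps $\psi$ from the box into $\RR$ which preserve $t$ and $\partial_t$. Let $\dis\psi$ be the supremum over $t$ of the distortion of $\psi_t$ relative to $g_0$. Put
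\[e(P)=\inf_\psi\big(M_\Lambda\dis\psi+\|\psi-\Psi_{j-1}\|_{C^1(\mathrm{top})}\big),\]
where $M_\Lambda$ is a large constant, and let $\psi_P$ be a near minimizer. Let $q(P)$ be the sum of the values of $q$ at $Q$ and at the image under $\Psi_{j-1}$ of the center of $P$. Define
\begin{equation}\label{U}
U(P)=\min\Big\{\eps,\ 2U^-(P)+\sum_{P'}e(P')+L\sqrt{q(P)}\Big\},
\end{equation}
where $P'$ runs over those neighbors of $P$, including $P$, for which $e$ is defined.

By \eqref{U}, sizes at least double from each generation to the next. So $q$ is at most $(\eps/L)^2$ on alive nodes of these generations, and it decays geometrically along their ancestors. Lemma \ref{harnack}(a) and Proposition \ref{drift}(b) then apply on both sides. Thus, whenever $e(P)$ is defined, both the box and its target have charts modelled on the \emph{same} cone $X$. Their error $\eta$ tends to zero as $L,i\to\infty$. Since $U\ge\delta^2$ in generation $J$, there are only finitely many generations.

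We obtain $\Psi_j$ by taking centers of mass of the $\psi_P$. The partition of unity is made of functions of $z$ at scale $r_j$ and of $t$ at scale $r_j^2$. Write
\[\Psi_j^*g_t=g_0+v,\qquad\partial_tv=-2\Ric_{g_0+v}+\mathcal L_V(g_0+v),\]
where $V$ is the pulled-back velocity of $\Psi_j$ relative to the worldlines. We claim that on the box of $P$,
\begin{equation}\label{vV}
\|v\|_{C^{10}}+\|\varrho^2V\|_{C^{10}}\le CU(P),
\end{equation}
with $C$ \emph{independent of $\Lambda$}. Here $V$ is measured by $|V|/\varrho$.

To see this, rescale to $r_j=1$. Two neighboring maps are $C^1$-close on the overlap of their tops, with error $\mu\le CU(P)$. So on the overlap of their boxes they differ by the flow of a Killing field $Z$ of $X$ of size $C\mu$, up to an error
\[C_\Lambda\big(\dis\psi_P+\dis\psi_{P'}+(\eta+\mu)\mu\big).\]
This error is at most $CU(P)$ by the choice of $M_\Lambda$, $\eps$ and $L$. The field $Z$ is a Killing field of $\IR^k\times Y$, so $|Z|+r^{l-1}|\nabla^lZ|\le C\mu$ for $l\ge1$ at every depth. A cut-off function $\zeta$ contributes $\nabla\zeta\cdot Z$ to $v$ and $\partial_t\zeta\,Z$ to $V$. This proves \eqref{vV}.

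Finally, interpolate between $\Psi_{j-1}$ and $\Psi_j$ on the tops, and use worldlines above generation $0$. This gives a single map $\Psi$. Let $U$ also denote the function on its domain obtained by summing the sizes of the nearby nodes of the same and adjacent generations. Then \eqref{vV} holds for $\Psi$ with a constant $C_\Lambda$, and $\varrho^2\Ric$ is $O(U/L)$ on both sides. Near the spatial boundary of the domain, $U\ge\eps$.

\subsection{The weighted estimate}

Extend the definition of $q(P)$ to $j\le J$ in the same way. Sums of $q(P)$ are over the nodes where it is defined.

\begin{Lemma}\label{source}
The time $t_1$ can be chosen so that, for all $j$,
\[\sum_{P\text{ of generation }j}\omega(P)\,r_j^{k+2}q(P)\le C_{T}\,\delta^2r_j^{-2\kappa'-3\theta}.\]
\end{Lemma}
\begin{proof}
The targets of the nodes with a given principal parent are separated in the target chart of that parent. Iterating Lemma \ref{harnack}(b) bounds their contribution by $C_TC^j\delta^2r_j^{-(m-4)}$. The count in that lemma, together with \eqref{pk}, also gives the bound $C_TC^j\delta^2r_j^{-2\kappa-\theta}$. Together these give $C_T\delta^2r_j^{-2\kappa'-2\theta}$.

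For a time $t\in[0,1]$, let $s_j(t)$ be the sum of $\omega r_j^kq$ over all net points of generation $j$ in that slice which descend from generation $0$ through points where $q$ is small enough for Lemma \ref{harnack}(b). In each time interval of length $r_j^2$, pick a time that nearly maximizes $s_j$. The corresponding points have bounded overlap in space-time. Thin their parents to a separated family and apply Lemma \ref{harnack}(b), and repeat this up to generation $0$. As before, the upper integral of $s_j$ is at most $C\delta^2r_j^{-2\kappa'-2\theta}$. Multiply by $r_j^{2\kappa'+3\theta}$, sum over $j$, and choose $t_1$ where the sum is at most twice its mean.
\end{proof}

Let $P$ have generation $j>J$, let $P_*$ be its principal ancestor of generation $j-p$, and let $t\in I$. Put
\[\mathsf U^2=\sum_{P'}\big(r_{P'}/r_{j-p}\big)^{k+2b'}U(P')^2.\]
The sum is over the nodes of generation at least $j-p$ whose interval contains $t$ and which lie within, or below, a bounded neighborhood of $P_*$. Here $r_{P'}$ is the scale of $P'$.

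\begin{Lemma}\label{local}
If $L$ and $i$ are large, then $e(P)\le CU^-(P)+C_\Lambda\Lambda^{p(b'-\sigma)}\mathsf U$.
\end{Lemma}
\begin{proof}
Consider a sequence of counterexamples with $L,i\to\infty$.

Suppose first that $\mathsf U$ stays bounded below. The two charts provide maps with distortion $o(1)$. By Lemma \ref{rigid} and \eqref{vV} for the parents, one of them is within $CU^-(P)+o(1)$ of $\Psi_{j-1}$ on the top. So the inequality holds.

Suppose now that $\mathsf U\to0$, and rescale to $r_{j-p}=1$. Then there are no dead nodes at any bounded depth below $P_*$. So $v(t)/\mathsf U$ subconverges to a tensor $h$ on a neighborhood of the singular set in $X^\circ$, with $\|h\|_{b'}+\|r\nabla h\|_{b'}\le C_\Lambda$. Since $L\to\infty$, we have $D\Ric(h)=0$. Lemma \ref{decay}(a) gives a vector field $Z$ with
\[\|h-\mathcal L_Zg\|_{C^3}\le C_\Lambda\Lambda^{p(b'-\sigma)}\]
near the box of $P$.

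Compose $\Psi_t$ with the flow of $-\mathsf UZ$, apply harmonic replacement, and extend along worldlines. This gives $\psi$ with
\[\dis\psi\le\big(C_\Lambda\Lambda^{p(b'-\sigma)}+o(1)\big)\mathsf U.\]
On the top, $\psi^{-1}\Psi_{j-1}$ is $O(\mathsf U)$-close to the identity, and its distortion is at most $C(U^-(P)+\dis\psi)$. Up to an error of the latter size plus $o(\mathsf U)$, it is the flow of a Killing field of $X$ of size $O(\mathsf U)$. Composing $\psi$ with this flow changes its distortion by $o(\mathsf U)$. The resulting competitor gives the inequality, a contradiction.
\end{proof}

\begin{Proposition}\label{comp}
Let $A_j$ be the sum of $\omega r_j^{k+2+2b}U^2$ over generation $j$. Then $\sum_jA_j=O(\delta^2)$ as $i\to\infty$. If $K\equiv0$, then
\[\limsup_{i\to\infty}\delta^{-2}\sum_jA_j\le C_{L,T}\,r_J^{1/5}.\]
\end{Proposition}
\begin{proof}
Insert Lemma \ref{local} into \eqref{U}, square, average over $t$, and sum. Each node is a parent of at most $C\Lambda^{k+2}$ nodes. At a given time it has at most $C\Lambda^{pk}$ descendants $p$ generations below. Using Lemma \ref{source} and $2b>2\kappa'+\frac12$, we get, for $j>J$,
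\[A_j\le C\Lambda^{-2b}A_{j-1}+C_\Lambda\Lambda^{-2p(b-b'+\sigma)}\sum_{l\ge j-p}\Lambda^{-2(b'-b)(l-j+p)}A_l+C_TL^2\delta^2r_j^{1/5}.\]
Choose $\Lambda$ and then $p$ so that, after summation over $j$, each of the first two terms is at most $\frac14\sum A_l$. Then
\[\sum_jA_j\le2\sum_{j\le J}A_j+C_{L,T}\,\delta^2r_J^{1/5}.\]
By \eqref{pk}, the first sum on the right is $O(\delta^2)$. If $K\equiv0$, it is $o(\delta^2)$ by dominated convergence.
\end{proof}

\section{Proof of the Liouville theorem}

\subsection{The linearized flow vanishes}

\begin{Lemma}
$K\equiv0$.
\end{Lemma}
\begin{proof}
We may assume that $t_1$ converges. Put $h(t)=-2\int_{t_1}^tK$, so that $\beta h=0$. By Lemma \ref{source} and Lemma \ref{harnack}(a), the tensor $h$ and its scale-invariant derivatives have locally finite $\|\cdot\|_B$, where $B=\frac m2+2\theta<m-1$.

By Proposition \ref{comp}, on compact subsets $\Psi$ differs by $O(\delta)$ from the identification by worldlines. So $v/\delta$ subconverges to a tensor $\tilde h$ with $\tilde h-h$ trivial. Moreover $\tilde h$ and its scale-invariant derivatives have locally finite $\|\cdot\|_b$.

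Take $b_1$ slightly larger than $\max(b,1)$, with $-b_1$ not a root. Then $b_1<b_*$ and $b_1<2+\kappa-\theta$. Put $\tilde h$ in Bianchi gauge with weight $b_1$. It then differs from $h$ by $\mathcal L_Zg$ with $Z$ harmonic, so $|\mathcal L_Zg|\le C/r$ locally. These bounds are square integrable in time. Hence $\|h\|_{b_1}$ is locally finite. As $T$ is arbitrary, the same holds on all of $X\times\IR$ for
\[H(t)=h(t+s)-h(t)=-2\int_t^{t+s}K,\]
where $s$ is any fixed number.

Now $\partial_tH=\Delta_LH$, and $H$ obeys the pointwise bound for $K$ in \eqref{K}. Apply Lemma \ref{interior} at scale $\rho\to\infty$, with $N$ large. For each $(z,t)$, the $L^2$-norm of $H$ on any fixed annulus of $C(Y)$ is $O(\rho^{\,b_1-2-\kappa+\theta})$. So $H=0$ for every $s$, and therefore $K=0$.
\end{proof}

\subsection{The flux of scalar curvature vanishes}

\begin{Lemma}\label{flux}
The average of $S$ over $Y$, regarded as a function on $\IR^k\times\IR^m\times\IR$, solves the heat equation across $\{r=0\}$.
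\end{Lemma}
\begin{proof}
Let $\phi_0(z,r^2)$ and $\xi(t)$ be smooth with compact support, and take $T$ large. Transplant $\phi_0$ to a function $\phi$ on $N$ down to generation $J$. In each later generation, replace $\phi$ by its values at the net points, averaged by the partition of unity, and interpolate on the tops. Gradients grow by at most a factor $C$ per generation. So, uniformly in $J$,
\[|\nabla^l\phi|\le C\varrho^{1-l-\theta}\qquad(l=1,2).\]
From now on constants may depend on all parameters except $J$ and $i$.

Let $\chi$ be a cut-off function with bounded scale-invariant derivatives. It vanishes near the spatial boundary of the domain of $\Psi$, and equals $1$ wherever $U<\eps$. Put
\[\mathcal E=\iint_{\operatorname{supp}\phi}U^2\varrho^{-3-\theta}\,dg_0\,dt.\]
We have $2b<m-3-\theta$. Above generation $0$ the support of $\phi$ is compact, and $U=o(\delta)$ there. Hence Proposition \ref{comp} gives $\limsup\delta^{-2}\mathcal E\le Cr_J^{1/5}$. Below, $\simeq$ denotes equality up to an error whose $L^1$-norm in time is $O(\mathcal E)$. Derivatives of $\chi$ produce only such errors, because $U\ge\eps$ on their support.

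Let $\tilde R$ and $\widetilde\Ric$ be the curvatures of $g_0+v$, and let $R_0$ and $\Ric_0$ be those of $g_0$. Using the metric $g_0$, define
\[\Pi=\nabla^2\phi-(\Delta\phi)g_0,\qquad\mathfrak m(t)=\int\chi\langle\Pi,v\rangle.\]
Since $\tilde R-R_0=\dv\dv v-\Delta\tr v+O(U^2\varrho^{-2})$, integration by parts gives
\begin{equation}\label{m1}
\mathfrak m\simeq\int\chi\phi\,(\tilde R-R_0).
\end{equation}

Next we differentiate $\mathfrak m$. We have $\dv\Pi=\Ric_0(\nabla\phi)$ and $|V|\le CU/\varrho$. Therefore $\int\chi\langle\Pi,\mathcal L_V(g_0+v)\rangle\simeq0$. Also
\[\dv\widetilde\Ric=\tfrac12d\tilde R+O(U^2\varrho^{-3}),\qquad\tr\widetilde\Ric=\tilde R+O(U^2\varrho^{-2}).\]
It follows that
\begin{equation}\label{m2}
\mathfrak m'\simeq-2\int\chi\langle\Pi,\widetilde\Ric\rangle\simeq\int\chi\,\tilde R\,\Delta\phi.
\end{equation}
Inserting \eqref{m1} and \eqref{m2} into $\int(\xi\mathfrak m)'\,dt=0$, we obtain
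\begin{equation}\label{cons}
\iint\chi\,\tilde R\,(\phi\,\xi'+\xi\,\Delta\phi)=\iint\chi\,\phi\,R_0\,\xi'+O(\mathcal E).
\end{equation}

By Lemma \ref{source}, the generations beyond $J$ contribute to either integral at most
\[C\delta^2\sum_{j>J}r_j^{\,m-3-\theta-2\kappa'-3\theta}\le C\delta^2r_J^{3/5}.\]
On the rest of the support of $\phi$ we have $\chi=1$ for large $i$. There the right-hand integral vanishes, since $R_0$ does not depend on time, and $\tilde R/\delta^2\to S$. The same bound shows that $S$ is locally integrable up to $r=0$. Divide \eqref{cons} by $\delta^2$, let $i\to\infty$, and then let $J\to\infty$. We get
\[\iint S\,(\partial_t+\Delta)(\phi_0\xi)=0,\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
By Lemma \ref{flux}, the average $\bar S$ of $S$ over $Y$ is a nonnegative solution of the heat equation on $\IR^n\times\IR$. By \eqref{K}, it tends to zero uniformly as $r\to\infty$. The Harnack inequality bounds its value at a given point by a fixed multiple of its value at a point with $r=\rho$ and time $\rho^2$ later. Letting $\rho\to\infty$ gives $\bar S\equiv0$. This contradicts $S\ge0$, $S\not\equiv0$. Hence $R\equiv0$ on $\RR$.
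\end{proof}

\end{document}
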